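\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,microtype,hyperref,parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}[corollary]{Proposition}
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[corollary]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[corollary]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The Oka principle with growth estimates}
\author{Claude}
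\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous map from a smooth affine variety $X$ to an affine Oka manifold is homotopic to a holomorphic map whose growth is bounded by an iterate of the growth of a spray on the target. The number of iterations depends only on $\dim X$. In particular, Grauert's classification of vector bundles holds in every rank over the ring of functions of finite iterated order. We also show that the Oka principle fails for maps of finite order, and that for algebraic targets any given number of iterated exponentials can be necessary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
An Oka principle turns a continuous solution of a problem into a holomorphic one, but it does not say how large that solution is. When the problem is algebraic, the size of the solution measures how much transcendence is needed to solve it. Throughout, an \textit{affine manifold} is a smooth irreducible closed algebraic subvariety of some $\C^q$. The following three results describe the situation for holomorphic maps, regular maps and objects of finite order.

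\begin{thm}[Gromov~\cite{Gromov}, extending Grauert~\cite{Grauert}]
Every continuous map from a Stein manifold to a manifold with a dominating spray is homotopic to a holomorphic map.
\end{thm}

\begin{thm}[Forstneri\v c~\cite{F06}]
A holomorphic map from an affine manifold to a manifold with an algebraic dominating spray is a limit of regular maps, provided it is homotopic to a regular map.
\end{thm}

\begin{thm}[Griffiths~\cite{Griffiths}, Cornalba and Griffiths~\cite{CG}]
Every topological line bundle on an affine manifold has a holomorphic structure of finite order.
\end{thm}

The proviso in the second theorem is essential, since many homotopy classes contain no regular map; see~\cite{LT} and \cite[Section~6.15]{Fbook}. In 1972 Griffiths~\cite{Griffiths} proposed the functions of finite order as the smallest class in which Grauert's theory might hold on affine varieties. This program, the Oka principle with growth conditions, was developed for vector bundles in~\cite{CG}; see also~\cite{Maican}. Growth conditions have been obtained for noncritical functions on affine curves~\cite{FO}, and Guo and Xie~\cite{GX} ask for quantitative invariants of Oka manifolds. We know of no published growth estimate in Gromov's theorem for general affine sources.

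The difficulty can be seen in Studer's homotopy theorem~\cite{Studer}, which isolates the topological part of the classical proofs. There a solution is assembled from small pieces, one piece at a time. Each piece costs a Runge approximation, and the number of pieces needed to reach radius $R$ is unbounded in $R$. We prove a homotopy theorem in which the number of approximations needed to reach any radius depends only on the dimension. This gives a growth estimate for all affine Oka targets. We also show that the iterated exponentials in the estimate cannot be avoided in general.

\subsection{Results}
A \textit{gauge} is an increasing function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(R)\geq e^R$. We write $\omega_k$ for its $k$-th iterate, with $\omega_0(R)=R$.

\begin{definition}
A map $f$ between affine manifolds \textit{grows at most like $\omega$} if, for all large $R$, we have $|f(z)|\leq\omega(R)$ whenever $|z|\leq R$. It has \textit{height at most $k$} if the same holds with $\exp_k(R^C)$ in place of $\omega(R)$ for some constant $C$.
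\end{definition}

The height does not depend on the affine embeddings. Holomorphic maps of height $0$ are regular, and those of height at most $1$ are the maps of finite order. Finite height is what value distribution theory calls finite iterated order.

\begin{definition}\label{spray}
Let $h\colon Z\to B$ be a regular submersion of affine manifolds, with $Z\subset\C^q$. A \textit{dominating spray} for $h$ is a holomorphic map $s\colon Z\times\C^m\to Z$ such that $h(s(y,t))=h(y)$, $s(y,0)=y$, and $\partial_ts(y,0)$ maps onto $\ker dh_y$. It is \textit{normalized} if $m=q$ and $\Pi(y)\coloneqq\partial_ts(y,0)$ is a projection of $\C^q$ onto $\ker dh_y$ that depends regularly on $y$. If $B$ is a point, we speak of a spray on $Z$.
\end{definition}

Regular projections $\Pi$ exist because $Z$ is affine. If $\sigma$ is a holomorphic right inverse of $\partial_ts(\cdot,0)$, then $s(y,\sigma(y)\Pi(y)t)$ is normalized. Every Stein Oka manifold has a dominating spray \cite[3.2.A]{Gromov}. Hence the next theorem applies to every affine Oka manifold $Y$, with a suitable gauge. We denote by $\D$ a closed ball in a Euclidean space.

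\begin{theorem}\label{t1}
For every $n$ there is an integer $c=c(n)$ with the following property. Let $X$ be an affine manifold of dimension $n$, and let $Y$ be an affine manifold with a normalized spray that grows at most like a gauge $\omega$.
\begin{enumerate}
\item Every continuous map $X\to Y$ is homotopic to a holomorphic map that grows at most like $\omega_c$.
\item The holomorphic maps that grow at most like $\omega_c$ are dense in $\cO(X,Y)$.
\item Let $f\colon X\times\D\to Y$ be continuous. Assume that the maps $f_p$, $p\in\partial\D$, are holomorphic and grow at most like an iterate of $\omega$, uniformly in $p$. Then $f$ is homotopic, relative to $X\times\partial\D$, to a family of holomorphic maps that grow at most like an iterate of $\omega$, uniformly in $p\in\D$.
\end{enumerate}
\end{theorem}

The sprays of the classical theory have finite height, as we recall in the appendix. For such targets Theorem~\ref{t1} says that the parametric Oka principle holds for maps of finite height. For vector bundles we obtain the following, where $\cE(X)$ is the ring of holomorphic functions of finite height on $X$.

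\begin{corollary}\label{bundles}
Let $X$ be an affine manifold. In every rank, the isomorphism classes of finitely generated projective $\cE(X)$-modules correspond bijectively to those of topological complex vector bundles on $X$. Moreover, every holomorphic vector bundle on $X$ has a Hermitian metric whose curvature has finite height, with a bound on the height that depends only on $\dim X$.
\end{corollary}

One cannot replace finite height by finite order, and no fixed height serves all algebraic Oka targets.

\begin{theorem}\label{t2}
\leavevmode
\begin{enumerate}
\item The surface $Y=\{(x,y,v)\in\C^2\times\C^*\colon xy=(v-1)(v-2)\}$ has a normalized spray of finite height. Some homotopy class of maps $(\C^*)^2\to Y$ contains no holomorphic map of finite order.
\item For every $k\geq1$ there are an affine Oka manifold $Y_k$ of dimension $k+1$ and a homotopy class of maps $\C^*\to Y_k$ in which the least height of a holomorphic map is exactly $k$.
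\end{enumerate}
\end{theorem}

\begin{remark}
The targets in Theorem~\ref{t2} carry nonconstant invertible regular functions, and the proof uses them. Griffiths' original question, whether finite order suffices for vector bundles of every rank, is not decided here. We have not tried to optimize $c(n)$, and we do not know whether $Y_k$ has a spray of finite height.
\end{remark}

Theorem~\ref{t1} and Corollary~\ref{bundles} are consequences of a homotopy theorem for submersions. For an affine manifold $X\subset\C^N=\R^{2N}$ put $X_R=X\cap(-R,R)^{2N}$. Let $P$ be a compact Hausdorff space.

\begin{definition}
Let $A$ be a subset of a Euclidean space. A map $f\colon A\times P\to\C^q$ is \textit{$M$-controlled} if it is continuous, $|f|\leq M$, and each $f_p=f(\cdot,p)$ is $M$-Lipschitz for the Euclidean distance on $A$.
\end{definition}

Given $h\colon Z\to B$, a map $f$ into $Z$ that depends on $z\in X$ and on parameters is called a \textit{lift} if $h\circ f$ is holomorphic in $z$. A \textit{homotopy of lifts} is always required to keep $h\circ f$ fixed.

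\begin{theorem}\label{t3}
Let $X\subset\C^N$ be an affine manifold, and let $h\colon Z\to B$ be a regular submersion of affine manifolds with a normalized spray that grows at most like a gauge $\omega$. Let $f\colon X\times P\to Z$ be a lift which is $\omega_k(R)$-controlled on $X_R\times P$ for all large $R$. Then there is a homotopy of lifts from $f$ to a lift $\varphi$ such that
\begin{enumerate}
\item the maps $\varphi_p$ are holomorphic and grow at most like $\omega_c$, uniformly in $p$, where $c$ depends only on $N$ and $k$;
\item the homotopy is stationary at every $p$ for which $f_p$ is holomorphic.
\end{enumerate}
If all $f_p$ are holomorphic on $X_{R_0}$, where $R_0\geq5$, then $\varphi$ can be chosen arbitrarily close to $f$ on $X_{R_0-2}\times P$.
\end{theorem}

\section{Proofs}
We replace a continuous lift by a family $F(z,x)$ of local holomorphic lifts, defined for $z$ near $x\in\R^{2N}$, and then remove the real parameters $x_{2N},\dots,x_1$ one at a time. To remove $x_l$, we cut space into slabs so thin that the maps attached to neighboring slabs differ by one short application of the spray. All slabs are then joined simultaneously.

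The induction over real directions goes back to Cartan~\cite{Cartan}. Choosing each scale much finer than the previous one is familiar from holonomic approximation and convex integration~\cite{EM}. The gluing by a fixed point argument adapts the standard one of~\cite{FP,Fbook,Gromov}. The classical Oka principle is not used in the proof of Theorem~\ref{t3}.

Subsection~\ref{s1} contains preliminary estimates, and Subsection~\ref{s2} the main step. In Subsection~\ref{s3} we deduce an Oka principle and a Runge theorem on boxes. Theorems~\ref{t3} and~\ref{t1} are proved in Subsection~\ref{s4}, and Theorem~\ref{t2} in Subsection~\ref{s5}.

\subsection{Preliminary estimates}\label{s1}
Fix $X$, $h\colon Z\to B$, the spray $s$ and the gauge $\omega$ as in Theorem~\ref{t3}, with $Z\subset\C^q$ and $\Pi$ as in Definition~\ref{spray}. The letter $C$ denotes constants that depend on these data, and $M$ is always assumed large in terms of these data. We write $E(M)$ for $\omega_c(M)$, where $c$ \textit{depends only on $N$} and may increase from one occurrence to the next. Thus $M^C\leq E(M)$, and sums, products, exponentials and compositions of such bounds are again at most $E(M)$.

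We use three simple facts without further mention.
\begin{itemize}
\item A map that is bounded by $M$, and $M$-Lipschitz on pairs of points at distance less than $1/M$, is $2M^2$-Lipschitz.
\item If $f$ is controlled on $A\times P$ and $A$ is bounded, then $p\mapsto f_p$ is continuous in the supremum norm.
\item A positive semialgebraic function of $M$ lies between $M^{-C}$ and $M^C$ for large $M$; see \cite[Section~2.6]{BCR}.
\end{itemize}

\begin{lemma}\label{tube}
There are a neighborhood $U\subset B\times\C^q$ of $\{(h(y),y)\colon y\in Z\}$ and a holomorphic map $r\colon U\to Z$ with the following properties.
\begin{enumerate}
\item $h(r(b,w))=b$ and $w-r(b,w)\in\ker\Pi(r(b,w))$.
\item The map $r$ is defined and $M^C$-Lipschitz on the set of points of $B\times\C^q$ within distance $M^{-C}$ of some $(h(y),y)$ with $|y|\leq M$.
\item $r(h(y),y+\nu)=y$ if $|y|\leq M$, $\nu\in\ker\Pi(y)$ and $|\nu|\leq M^{-C}$.
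\end{enumerate}
\end{lemma}

\begin{proof}
The regular map $(y,\nu)\mapsto(h(y),y+\nu)$ from the vector bundle $\ker\Pi$ to $B\times\C^q$ is a local biholomorphism along the zero section, and it is a closed embedding of that section. As in the tubular neighborhood theorem \cite[Section~8.9]{BCR}, it maps a semialgebraic neighborhood of the zero section biholomorphically onto a semialgebraic open set $U$. Let $r$ be the first component of the inverse. By compactness, (2) and (3) hold for each $M$ with some positive radius and some finite Lipschitz constant. Both can be chosen as semialgebraic functions of $M$, which gives the stated bounds.
\end{proof}

Applied to the map from $X$ to a point, the lemma gives a holomorphic retraction $r_X$ onto $X$. The next lemma is a standard application of H\"ormander's estimates.

\begin{lemma}\label{extension}
Let $V\subset(-M,M)^{2N}$ be open and convex, and let $V'$ be the set of points at distance more than $1/M$ from its complement. There is a linear map $T\colon H^\infty(X\cap V)\to H^\infty(V')$ of norm at most $M^C$ with $T\phi=\phi$ on $X\cap V'$. Moreover, $\phi$ is $M^C\|\phi\|_\infty$-Lipschitz on $X\cap V'$.
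\end{lemma}

\begin{proof}
Define $V''$ like $V'$, with $1/(2M)$ in place of $1/M$. By Lemma~\ref{tube} there is $\eta=M^{-C}$ such that $r_X$ maps $\{z\in V''\colon\dist(z,X)<2\eta\}$ into $V$. Choose a smooth cutoff function $\chi$ that equals $1$ where $\dist(\cdot,X)\leq\eta/2$ and $0$ where $\dist(\cdot,X)\geq\eta$, with $|d\chi|\leq C/\eta$.

Let $\Phi=\sum|p_i|^2$, where the polynomials $p_i$ define $X$. Then $\Phi\leq M^C$ on $V$, and $\Phi\geq M^{-C}$ on the part of $V$ where $d\chi\neq0$. By \cite[Theorem~4.4.2]{Hormander}, the equation $\bar\partial u=(\phi\circ r_X)\bar\partial\chi$ has a solution on $V''$ with
\[
\int_{V''}|u|^2\Phi^{-N}\leq M^C\|\phi\|_\infty^2 .
\]
Take the solution of least norm, which is linear in $\phi$. It is smooth, and it vanishes on $X$ because $\Phi^{-N}$ is not integrable near any point of $X$. Put $T\phi=\chi\cdot(\phi\circ r_X)-u$. The mean value inequality bounds $T\phi$ on $V'$. For the last assertion, apply this with $2M$ in place of $M$ and use the Cauchy estimates.
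\end{proof}

The last assertion, applied to the affine manifold $Z\times\C^q$, shows that $s$ is $E(M)$-controlled on $\{|y|\leq M,\ |t|\leq M\}$.

\begin{lemma}\label{inverse}
There is $K=E(M)$ such that, on the set of pairs $y,y'\in Z$ with $h(y)=h(y')$, $|y|\leq M$ and $|y-y'|\leq1/K$, there is a holomorphic $K$-Lipschitz map $\tau$ into $\C^q$ with
\[
s(y,\tau(y,y'))=y',\qquad \tau(y,y)=0.
\]
\end{lemma}

\begin{proof}
Put $\Theta(y,t)=s(y,t)+\bigl(\id-\Pi(s(y,t))\bigr)t$. Then $\Theta(y,0)=y$ and $\partial_t\Theta(y,0)=\id$. The map $\Theta$ is $L$-controlled for $|y|\leq M+1$ and $|t|\leq1$, where $L=E(M)$. By the Cauchy estimates, $|\partial_t\Theta-\id|\leq1/2$ for $|t|\leq L^{-2}$. Hence for $|y'-y|<L^{-2}/2$ the equation $\Theta(y,t)=y'$ has a unique solution $t=\tau(y,y')$ with $|t|\leq L^{-2}$. It is holomorphic and $4L$-Lipschitz in $(y,y')$. If $L$ was taken large enough, we may apply $r(h(y),\cdot)$ to both sides of the equation, and Lemma~\ref{tube}(3) gives $s(y,t)=y'$.
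\end{proof}

The transition across a slab will be made by the following step function.

\begin{lemma}\label{step}
For $A\geq1$ there is an entire function $\theta$ with $|\theta(\zeta)|\leq\exp(2A^2e^{\pi|\im\zeta|})$ on $\C$ and
\[
|\theta(\zeta)|\leq e^{-A^2/2}\ \text{ if }|\re\zeta+1|\leq\tfrac12,\qquad
|\theta(\zeta)-1|\leq e^{-A^2/2}\ \text{ if }|\re\zeta-1|\leq\tfrac12 .
\]
\end{lemma}

\begin{proof}
Put $w=A\sin(\pi\zeta/2)$ and $\theta(\zeta)=\frac12+\pi^{-1/2}\int_0^we^{-t^2}dt$. The global bound follows from $|w|\leq Ae^{\pi|\im\zeta|/2}$. If $\zeta=a+ib$ with $|a-1|\leq1/2$, then $\re w>0$ and
\[
\re w^2=\tfrac12A^2(1-\cos\pi a\cosh\pi b)\geq\tfrac12A^2 .
\]
Therefore $1-\theta(\zeta)=\pi^{-1/2}\int_0^\infty e^{-(w+t)^2}dt$ has modulus at most $e^{-A^2/2}$. Finally, $\theta(-\zeta)=1-\theta(\zeta)$.
\end{proof}

Let $u_1,\dots,u_{2N}$ be the real coordinates of $\C^N$, in any order. A \textit{box} is a product of bounded open intervals in these coordinates. Fix $l$, and let $\zeta$ be the function $z_i$ or $-\sqrt{-1}\,z_i$ whose real part is $u_l$. For $0<\delta<1$ and $j\in\Z$ put $a_j=2j\delta$ and
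\[
S_j=\{a_j-\delta/4<u_l<a_{j+1}+\delta/4\},\qquad O_j=S_{j-1}\cap S_j=\{|u_l-a_j|<\delta/4\}.
\]
Define $\widehat S_j$ and $\widehat O_j$ in the same way with $\delta/2$ in place of $\delta/4$. Let $\chi_j$ be a smooth function of $u_l$ with values in $[0,1]$ that equals $1$ for $u_l\leq a_j-\delta/16$ and $0$ for $u_l\geq a_j+\delta/16$, with $|d\chi_j|\leq C/\delta$.

\begin{lemma}\label{cousin}
Let $W$ be a box with sides of length at most $3M$. There is a linear map $\cL$, of norm at most $CM/\delta$ in the supremum norms, that sends a tuple $\beta_j\in H^\infty(W\cap O_j)$ to a tuple $v_j\in H^\infty(W\cap S_j)$ with $v_j-v_{j-1}=\beta_j$ on $W\cap O_j$.
\end{lemma}

\begin{proof}
On $W\cap S_j$ put $\tilde v_j=\chi_j\beta_j+(\chi_{j+1}-1)\beta_{j+1}$, extending each product by zero. Then $\tilde v_j-\tilde v_{j-1}=\beta_j$. So the derivatives $\partial\tilde v_j/\partial\bar\zeta$ define one function on $W$. It is bounded by $C\|\beta\|/\delta$ and is holomorphic in the other complex coordinates. The box $W$ is the product of a rectangle in the $\zeta$-plane and a box in $\C^{N-1}$. Subtract from each $\tilde v_j$ the Cauchy transform of this function over the rectangle.
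\end{proof}

\subsection{Removing one real parameter}\label{s2}
Let $I=I_1\times\dots\times I_{2N}$ be a box, $\rho>0$ and $0\leq l\leq2N$. For $x\in I_1\times\dots\times I_l$ put
\[
V(x)=\{z\in\C^N\colon |u_i(z)-x_i|<\rho\text{ for }i\leq l,\ \ u_i(z)\in I_i\text{ for }i>l\}.
\]

\begin{definition}
A \textit{family of level $l$} over $(I,\rho)$ is a map $F(z,x,\lambda,p)\in Z$, defined for $x\in I_1\times\dots\times I_l$, $z\in X\cap V(x)$ and $(\lambda,p)\in[0,1]\times P$, such that $F$ is holomorphic in $z$ and $g=h\circ F$ does not depend on $x$.
\end{definition}

A family of level $0$ consists of holomorphic lifts on $X\cap I$. We usually omit $(\lambda,p)$ from the notation. Control always includes the Lipschitz condition in all variables except $p$, and in particular in homotopy parameters.

\begin{proposition}\label{main}
Let $I\subset(-M,M)^{2N}$, $1/M\leq\rho\leq1$, and let $F$ be an $M$-controlled family of level $l\geq1$ over $(I,\rho)$. Let $I'$ be obtained by shortening each $I_i$ by $\rho$ at both ends, and write $x=(x',x_l)$. Then there are a family $F'$ of level $l-1$ over $(I',\rho/2)$ and, on its domain, an $E(M)$-controlled homotopy of lifts from $F(z,x',u_l(z))$ to $F'(z,x')$, such that:
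\begin{enumerate}
\item the homotopy is stationary at every $(\lambda,p)$ for which $F$ does not depend on $x_l$;
\item $|F'-F|\leq1/M$ at every point $(z,x',\lambda,p)$ at which $F$ does not depend on $x_l$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: scales.}
Choose $K=E(M)\geq M$ such that the following holds over $\{y\in Z\colon|y|\leq M+1\}$.
\begin{itemize}
\item The maps $h$ and $\Pi$ are $K$-controlled, and so is $s$ for $|t|\leq2$.
\item The map $r$ is defined and $K$-Lipschitz within distance $1/K$ of the points $(h(y),y)$, and Lemma~\ref{tube}(3) holds for $|\nu|\leq1/K$.
\item Lemma~\ref{inverse} holds with this $K$.
\end{itemize}
Put $\delta=K^{-10}$ and $\eps=\exp(-1/(2\delta^2))$. Since $M$ is large, $\eps$ is smaller than each fixed negative power of $K$ that occurs below.

Take $\theta$ from Lemma~\ref{step} with $A=1/\delta$, and put $\theta_j=\theta((\zeta-a_j)/\delta-1)$. Then
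\begin{equation}\label{theta}
|\theta_j|\leq\eps\ \text{ on }\widehat O_j,\qquad|\theta_j-1|\leq\eps\ \text{ on }\widehat O_{j+1},
\end{equation}
and $\theta_j$ is $E(M)$-controlled on $\widehat S_j\cap\{|\im\zeta|\leq M+2\}$.

Let $W(x')$ be the box on which $F'(\cdot,x')$ is to be defined, and let $W^t(x')$ be the box obtained by lengthening each of its sides by $t$ at both ends. As $x'$ varies, these boxes are translated in the directions $u_1,\dots,u_{l-1}$. The translations preserve the slabs.

\textit{Step 2: maps on the slabs.}
Put $F_j(z,x')=F(z,x',a_j)$. Since $11\delta<\rho/2$, both $F_j$ and $F_{j+1}$ are defined on $X\cap W^{8\delta}(x')\cap\widehat S_j$, and they differ there by at most $2M\delta$. On this set define, for $v\in\C^q$ with $|v|<2\delta$,
\begin{equation}\label{bj}
y_j(v)=r(g,F_j+v),\qquad
b_j(v)=s\bigl(y_j(v),\ \theta_j\cdot\tau(y_j(v),y_{j+1}(v))\bigr).
\end{equation}
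We have $|y_j(v)-F_j|\leq2K\delta$ and $|y_{j+1}(v)-y_j(v)|\leq2K^2\delta$. So $\tau$ is defined in~\eqref{bj} and has norm at most $2K^3\delta$. The maps $b_j$ are holomorphic in $(z,v)$, they are $E(M)$-controlled, and $h\circ b_j=g$.

The map $b_j$ may be very large in the middle of its slab. Near the edges, however, \eqref{theta} gives
\begin{equation}\label{edge}
|b_j(v)-y_j(v)|\leq K\eps,\qquad|b_{j-1}(v)-y_j(v)|\leq K\eps\qquad\text{on }\widehat O_j .
\end{equation}
We will use the variable $v$ to make neighboring maps agree.

\textit{Step 3: the matching equation.}
The vector $\nu_j(v)=F_j+v-y_j(v)$ lies in $\ker\Pi(y_j(v))$ and has norm at most $4K\delta$. On $X\cap W^{8\delta}(x')\cap\widehat O_j$ put
\begin{align*}
e_j^+(v)&=b_j(v)+\bigl(\id-\Pi(b_j(v))\bigr)\nu_j(v)-F_j-v,\\
e_j^-(v)&=b_{j-1}(v)+\bigl(\id-\Pi(b_{j-1}(v))\bigr)\nu_j(v)-F_j-v .
\end{align*}
Then $e_j^+=(b_j-y_j)+(\Pi(y_j)-\Pi(b_j))\nu_j$, and similarly for $e_j^-$. Thus $|e_j^\pm|\leq2K\eps$ by~\eqref{edge}. By Lemma~\ref{tube}(3),
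\[
b_j(v)=r(g,F_j+v+e_j^+(v)),\qquad b_{j-1}(v)=r(g,F_j+v+e_j^-(v)).
\]
Consequently $b_j(v_j)=b_{j-1}(v_{j-1})$ on $X\cap O_j$ whenever
\begin{equation}\label{match}
v_j-v_{j-1}=e_j^-(v_{j-1})-e_j^+(v_j).
\end{equation}

\textit{Step 4: extension off $X$.}
Let $\{\phi_\alpha\}$ be a $C/\delta$-Lipschitz partition of unity on $\R^{l-1}$, indexed by $\alpha\in\delta\Z^{l-1}$, with $\phi_\alpha$ supported in $\{|x'-\alpha|_\infty\leq\delta\}$. Let $T_{\alpha,j}$ be the operator of Lemma~\ref{extension} for the box $W^{4\delta}(\alpha)\cap\widehat O_j$, with $8/\delta$ in place of $M$. If $|x'-\alpha|_\infty\leq2\delta$, this box lies in $W^{8\delta}(x')$, and the extensions are defined on the $\delta/8$-neighborhood of $W^\delta(x')\cap O_j$. Replace $e_j^\pm$ by
\[
\sum_\alpha\phi_\alpha(x')\,T_{\alpha,j}\bigl[e_j^\pm(\cdot,x',v)\bigr](z),\qquad z\in W^\delta(x')\cap O_j .
\]
This does not change the values on $X$. The operators are linear and have norm at most $K^C$. Hence the new maps are holomorphic in $(z,v)$ and bounded by $\eps'=K^C\eps$. They are $E(M)$-controlled, by linearity in the variables other than $z$ and by the Cauchy estimates in $z$.

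\textit{Step 5: solution of the matching equation.}
Fix $(x',\lambda,p)$, and let $\cL$ be given by Lemma~\ref{cousin} for the box $W^\delta(x')$. On the closed ball of radius $2\eps'$ in the space of tuples $\beta_j\in H^\infty(W^\delta(x')\cap O_j)^q$, consider the map
\[
\beta\longmapsto\Bigl(e_j^-\bigl((\cL\beta)_{j-1}\bigr)-e_j^+\bigl((\cL\beta)_j\bigr)\Bigr)_j .
\]
Here $\|\cL\beta\|\leq K^C\eps\leq\delta$, and $|\partial_ve_j^\pm|\leq C\eps'/\delta$ for $|v|\leq\delta$. So the map sends the ball to itself and has Lipschitz constant at most $K^C\eps\leq1/2$. Let $\beta$ be its fixed point. Then $v=\cL\beta$ solves~\eqref{match}, and $|v_j|\leq K^C\eps$.

After a translation, the Banach space and $\cL$ do not depend on $x'$. The contraction depends continuously on $p$ and is $E(M)$-Lipschitz in $(x',\lambda)$, so the same holds for its fixed point. Together with the Cauchy estimates in $z$, this shows that $v_j$ is $E(M)$-controlled for $z\in W(x')$ with $a_j-\delta/8\leq u_l\leq a_{j+1}+\delta/8$. By Step~3, the formulas
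\[
F'=b_j(v_j)\qquad\text{on }X\cap W(x')\cap S_j
\]
define an $E(M)$-controlled family of level $l-1$.

\textit{Step 6: the homotopy.}
Let $\vartheta_j$ be the function of $u_l$ that equals $0$ on $\widehat O_j$, equals $1$ on $\widehat O_{j+1}$, and is affine in between. For $\mu\in[0,1]$ define $b_j^\mu$ by~\eqref{bj}, with $v=\mu v_j$ and with $\mu\theta_j+(1-\mu)\vartheta_j$ in place of $\theta_j$. On $O_j$, both $b_{j-1}^\mu$ and $b_j^\mu$ are within $K^C\eps$ of $F_j$. We may therefore put
\[
G_\mu=\begin{cases}
r\bigl(g,\chi_jb_{j-1}^\mu+(1-\chi_j)b_j^\mu\bigr)&\text{if }|u_l-a_j|\leq\delta/8,\\
b_j^\mu&\text{if }a_j+\delta/16\leq u_l\leq a_{j+1}-\delta/16 .
\end{cases}
\]
This is an $E(M)$-controlled homotopy of lifts with $G_1=F'$. The map $G_0$ is within $K^5\delta<1/K$ of $F(z,x',u_l(z))$. Applying $r(g,\cdot)$ to the segment between these two maps completes the homotopy.

Suppose that $F$ does not depend on $x_l$ for some $(\lambda,p)$. For this parameter the term $\tau$ in~\eqref{bj} vanishes. Hence $e_j^\pm=0$ and $v_j=0$, and the homotopy is stationary. This proves~(1). If $F_j=F_{j+1}$ at a single point of $S_j$, then $F'=r(g,F_j+v_j)$ at that point. So $|F'-F_j|\leq K^C\eps\leq1/M$ there, which proves~(2).
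\end{proof}

\subsection{Existence and approximation on boxes}\label{s3}
Each of the next two results follows from $2N$ applications of Proposition~\ref{main}.

\begin{proposition}\label{box}
Let $2\leq R\leq M$, and let $f\colon X_R\times[0,1]\times P\to Z$ be an $M$-controlled lift. Then over $X_{R-1}$ there is an $E(M)$-controlled homotopy of lifts from $f$ to a lift that is holomorphic in $z$. It is stationary at every $(\lambda,p)$ for which $f$ is holomorphic.
\end{proposition}

\begin{proof}
Put $g=h\circ f$, $I=(-R+\frac12,R-\frac12)^{2N}$ and $\rho=M^{-C'}$, where $C'$ is a large constant. Regard $x\in I$ as a point of $\C^N$, with complex coordinates $\xi_1,\dots,\xi_N$, and let $z\in X\cap V(x)$. By Lemma~\ref{tube}, $r_X$ maps a neighborhood of the closed polydisc of radius $4\rho$ about $x$ to points of $X_R$ within $M^C\rho$ of $z$, where $C$ does not depend on $C'$. Put
\[
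\tilde f(z,x)=\frac1{(2\pi\sqrt{-1})^N}\int_{|w_i-\xi_i|=4\rho}\frac{f(r_X(w))\,dw_1\cdots dw_N}{(w_1-z_1)\cdots(w_N-z_N)} .
\]
The kernel has integral $1$ and total variation at most $2^N$. Hence $|\tilde f(z,x)-f(z)|\leq2^NM^{C+1}\rho$. If $C'$ is large, then $F^{2N}=r(g,\tilde f)$ is an $E(M)$-controlled family of level $2N$ over $(I,\rho)$. Applying $r(g,\cdot)$ to a segment joins $f(z)$ to $F^{2N}(z,u(z))$, where $u=(u_1,\dots,u_{2N})$.

Proposition~\ref{main} now gives families $F^l$ of level $l$ for $l=2N-1,\dots,0$. In total, the sides of $I$ are shortened by less than $2\rho$ at each end. For $z\in X_{R-1}$ we may therefore put $x'=(u_1(z),\dots,u_{l-1}(z))$ in the homotopy that leads to $F^{l-1}$. Concatenating these homotopies joins $f$ to the holomorphic lift $F^0$.

If $f$ is holomorphic at $(\lambda,p)$, then $\tilde f(z,x)=f(z)$ by Cauchy's formula. Every step is then stationary by Proposition~\ref{main}(1).
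\end{proof}

\begin{proposition}\label{runge}
Let $2\leq R\leq R'\leq M$. Let $\sigma$ be a holomorphic lift on $X_{R'}\times P$, and let $H_\lambda$, $\lambda\in[0,1]$, be a homotopy of holomorphic lifts on $X_R\times P$ with $H_0=\sigma$. Assume that both are $M$-controlled. Then there is an $E(M)$-controlled homotopy of holomorphic lifts $\widetilde H_\lambda$ on $X_{R'-1}\times P$ with
\[
\widetilde H_0=\sigma,\qquad|\widetilde H_\lambda-H_\lambda|\leq1/M\ \text{ on }X_{R-1}\times P .
\]
It is stationary at every $p$ at which $H$ is stationary.
\end{proposition}

\begin{proof}
We enlarge the box in one direction at a time. Put $\rho=1/(100N)$. Let $W_i$ be the box centered at $0$ whose sides have half-length $R'-2i\rho$ in the first $i$ directions and $R-2i\rho$ in the others. Start with $H^0=H$ on $X\cap W_0$, and suppose that $H^{i-1}$ is defined on $X\cap W_{i-1}$ with $H_0^{i-1}=\sigma$.

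Let $I$ be obtained from $W_{i-1}$ by changing the $i$-th half-length to $R'-(2i-1)\rho$. Let $\kappa\colon\R\to[0,1]$ be $4$-Lipschitz, with $\kappa(x)=1$ for $|x|\leq R-\frac12$ and $\kappa(x)=0$ for $|x|\geq R-\frac14$. With $u_i$ listed as the first coordinate, the formulas
\[
F(z,x,\lambda)=\begin{cases}
H^{i-1}_{\lambda\kappa(x)}(z)&\text{if }|x|\leq R-\frac18,\\
\sigma(z)&\text{if }|x|\geq R-\frac14
\end{cases}
\]
define an $E(M)$-controlled family of level $1$ over $(I,\rho)$. Apply Proposition~\ref{main} with a control constant of at least $2NM$, and let $H^i$ be the restriction of the result to $X\cap W_i$.

By Proposition~\ref{main}(1), $H^i_\lambda=\sigma$ if $\lambda=0$, and also at every $p$ at which $H^{i-1}$ is stationary. By Proposition~\ref{main}(2), $|H^i-H^{i-1}|\leq1/(2NM)$ on $X_{R-1}$. Hence $\widetilde H=H^{2N}$ has the required properties.
\end{proof}

\subsection{The proofs of Theorems~\ref{t3} and~\ref{t1}}\label{s4}
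Passing to all of $X$ takes infinitely many steps. We keep the estimate by letting each new radius be as large as the previous solution.

\begin{proof}[Proof of Theorem~\ref{t3}]
In this proof $E$ may also depend on $k$. All homotopies will be stationary at those $p$ for which $f_p$ is holomorphic. We write $*$ for concatenation and $\bar\alpha$ for the reverse of $\alpha$.

We construct numbers $R_\nu$ and $M_\nu\geq R_\nu+4$, and $M_\nu$-controlled homotopies of lifts $\gamma^\nu$ over $X_{R_\nu}$ from $f$ to holomorphic lifts $\varphi^\nu$. If all $f_p$ are holomorphic on $X_{R_0}$, let $\gamma^0$ be constant. Otherwise take $R_0=5$ and obtain $\gamma^0$ from Proposition~\ref{box}. In both cases $M_0$ may be taken as large as we like.

Given $\gamma^\nu$, put $R_{\nu+1}=M_\nu$. Proposition~\ref{box} gives a homotopy $\alpha$ over $X_{R_{\nu+1}+1}$ from $f$ to a holomorphic lift $\sigma$. Over $X_{R_\nu}$ the path $\bar\alpha*\gamma^\nu$ joins the holomorphic lifts $\sigma$ and $\varphi^\nu$. Apply Proposition~\ref{box} to this path, with $\lambda$ as the path parameter. Over $X_{R_\nu-1}$ it deforms the path, with fixed ends, to a path $H$ of holomorphic lifts.

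Let $L_\nu=E(M_\nu)\geq M_\nu$ be a control constant for $\alpha$ and $H$. Proposition~\ref{runge} with $M=e^{L_\nu}$ gives a path $\widetilde H$ of holomorphic lifts over $X_{R_{\nu+1}}$ that starts at $\sigma$ and satisfies
\begin{equation}\label{close}
|\widetilde H-H|\leq e^{-L_\nu}\qquad\text{over }X_{R_\nu-2}.
\end{equation}
Put $\gamma^{\nu+1}=\alpha*\widetilde H$ and $\varphi^{\nu+1}=\widetilde H_1$. We can take $M_{\nu+1}=\omega_a(M_\nu)\geq e^{L_\nu}$, where $a$ depends only on $N$ and $k$.

By~\eqref{close}, the $\varphi^\nu$ converge to a holomorphic lift $\varphi$, and $|\varphi-\varphi^\nu|\leq2e^{-L_\nu}$ over $X_{R_\nu-2}$. The case $\nu=0$ gives the approximation statement. For large $R$ choose $\nu\geq1$ with $R_\nu-2\leq R<R_{\nu+1}-2$. Since $M_{\nu-1}=R_\nu$, we get for $|z|\leq R$
\[
|\varphi(z,p)|\leq M_{\nu+1}+1=\omega_{2a}(R_\nu)+1\leq\omega_{2a+2}(R).
\]

It remains to join $f$ to $\varphi$ over all of $X$. Over $X_{R_\nu-2}$, let $\eta^\nu$ be the path obtained by applying $r(h\circ f,\cdot)$ to the segment from $\varphi^\nu$ to $\varphi$, and put $\Gamma^\nu=\gamma^\nu*\eta^\nu$. Over the same set we have homotopies with fixed ends
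\[
\Gamma^{\nu+1}=\alpha*\widetilde H*\eta^{\nu+1}\simeq\alpha*H*\eta^\nu\simeq\alpha*\bar\alpha*\gamma^\nu*\eta^\nu\simeq\Gamma^\nu .
\]
The first one is obtained by applying $r$ to segments, which is possible by~\eqref{close} and Lemma~\ref{tube}.

Put $\Delta^0=\Gamma^0$, and suppose that $\Delta^\nu\simeq\Gamma^\nu$ has been chosen. Take a homotopy with fixed ends from $\Gamma^{\nu+1}$ to $\Delta^\nu$ over $X_{R_\nu-2}$. Multiply its parameter by a cutoff function that equals $1$ on $X_{R_\nu-3}$ and has compact support in $X_{R_\nu-2}$. This gives $\Delta^{\nu+1}\simeq\Gamma^{\nu+1}$ with $\Delta^{\nu+1}=\Delta^\nu$ over $X_{R_\nu-3}$. The paths $\Delta^\nu$ stabilize on compact sets, and their limit is the required homotopy.
\end{proof}

For maps into a fixed manifold, the control assumed in Theorem~\ref{t3} can always be arranged by the following lemma.

\begin{lemma}\label{contraction}
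For every large $R_*$ there is a homotopy $d_t\colon X\to X$, $t\in[0,1]$, such that $d_0=\id$, $d_t(z)=z$ for $|z|\leq R_*$, $|d_t(z)|\leq|z|$ and $|d_1|\leq R_*$. It is $\exp(R^C)$-controlled on $X_R\times[0,1]$ for large $R$.
\end{lemma}

\begin{proof}
The semialgebraic function $|z|^2$ has finitely many critical values on $X$. So for large $R_*$ the vector field $-\nabla|z|/\bigl|\nabla|z|\bigr|^2$ is smooth on $X\cap\{|z|\geq R_*\}$, and $|z|$ decreases at unit speed along it. Being semialgebraic, the field is $R^C$-controlled on $X\cap\{R_*\leq|z|\leq R\}$ for large $R$. Let $d_t(z)$ be obtained by following it from $z$ for time $t\max(|z|-R_*,0)$. The Lipschitz bound follows from Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
A generic linear projection embeds $X$ in $\C^{2n+1}$. The norms given by two embeddings are bounded by powers of each other at infinity, so a change of embedding costs one more iteration of $\omega$. We may thus assume $N=2n+1$. We apply Theorem~\ref{t3} with $Z=Y$ and $B$ a point.

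(1) We may assume that the given map $f$ is smooth. It is homotopic to $f\circ d_1$, which is $\omega_2(R)$-controlled on $X_R$ for large $R$. Theorem~\ref{t3} applies with $k=2$.

(2) If $f$ is holomorphic, take $R_*$ so large that $f\circ d_1=f$ on a given $X_{R_0}$, and use the approximation statement of Theorem~\ref{t3}.

(3) After a homotopy relative to $\partial\D$, we may assume that $f_p=f_{p/|p|}$ for $|p|\geq1/2$, where $\D$ is the unit ball. These maps are holomorphic, hence uniformly Lipschitz on $A=X\cap\{|z|\leq R_*\}$. Approximate $f$ near $A\times\D$ by a smooth map into $\C^q$. Interpolate between $f$ and the approximation with a smooth cutoff function that equals $1$ on $A\times\{|p|\leq1/2\}$ and vanishes for $p\in\partial\D$, and retract to $Y$. After this further homotopy, all $f_p$ are uniformly Lipschitz on $A$. Now put
\[
f'_p=f_{2p}\circ d_1\quad(|p|\leq\tfrac12),\qquad f'_p=f_{p/|p|}\circ d_{2-2|p|}\quad(|p|\geq\tfrac12).
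\]
This family is homotopic to $f$ relative to $\partial\D$. By Lemmas~\ref{extension} and~\ref{contraction}, it is $\omega_k(R)$-controlled on $X_R\times\D$ for some $k$ and all large $R$. Apply Theorem~\ref{t3} with $P=\D$.
\end{proof}

\subsection{The proof of Theorem~\ref{t2}}\label{s5}

\begin{proof}[Proof of Theorem~\ref{t2}(1)]
Put $Q(v)=(v-1)(v-2)$. The regular vector fields
\[
xv\,\partial_v+vQ'(v)\,\partial_y,\qquad yv\,\partial_v+vQ'(v)\,\partial_x,\qquad x\,\partial_x-y\,\partial_y
\]
span the tangent bundle of $Y$. The first has the flow
\[
(x,y,v)\longmapsto\Bigl(x,\ y+\frac{Q(ve^{tx})-Q(v)}x,\ ve^{tx}\Bigr),
\]
the second has the symmetric flow, and the third has the flow $(e^tx,e^{-t}y,v)$. The composition of the three flows is a dominating spray of finite height with regular derivative at $t=0$. This derivative has a regular right inverse, so normalizing the spray does not increase its height.

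The sphere $S=\{1\leq v\leq2,\ y=-\bar x\}\subset Y$ meets the line $D=\{x=0,\ v=1\}$ transversally in one point. Retract $X=(\C^*)^2$ onto the unit torus $T$, and map $T$ onto $S$ with degree one. For every map $f=(x,y,v)$ in the resulting homotopy class, the line bundle $f^*\cO(D)$ has degree $\pm1$ on $T$, and $v\colon X\to\C^*$ is null-homotopic.

Suppose that such an $f$ is holomorphic of finite order. Then $v=e^u$ with $u$ holomorphic. Both $v$ and $1/v$ have finite order, so $\re u$ has polynomial growth. Estimating its Fourier coefficients on the tori $\{|z_1|=R_1,\ |z_2|=R_2\}$ shows that $u$ is a Laurent polynomial.

If $u$ is constant, then $f(X)$ either misses $D$ or lies in the contractible set $\{v=1\}$, and the degree is zero. If $u$ is not constant, the divisor $f^*D$ is supported in $\{u\in2\pi i\Z\}$. Each of its components is then an algebraic curve. These curves are principal divisors, because $\C[z_1^{\pm1},z_2^{\pm1}]$ is factorial. Only finitely many of them meet $T$, so the degree is again zero. Both cases contradict the choice of the homotopy class.
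\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}(2)]
On $\C^{k+1}$, with coordinates $w_0,\dots,w_k$, define polynomials
\[
v_0=1+w_0,\qquad v_j=1+(v_{j-1}-1)^2w_j\quad(1\leq j\leq k),
\]
and let $Y_k=\{v_0v_1\cdots v_k\neq0\}$. This affine manifold is an iterated complement of graphs of meromorphic functions, of the kind studied by Hanysz~\cite{Hanysz}. The recursive formulas
\[
w_0=e^{t_0}-1,\qquad w_j=\frac{\exp\bigl(t_j(v_{j-1}-1)^2\bigr)-1}{(v_{j-1}-1)^2}
\]
have removable singularities and define a holomorphic map $\C^{k+1}\to Y_k$. Solving successively for $t_0,\dots,t_k$ shows that it is surjective. Its Jacobian matrix is triangular with nowhere vanishing diagonal. So $Y_k$ is strongly dominable. Strongly dominable manifolds are Oka, by a theorem of An, Du, Guo, Wang and Xie~\cite{ADGWX}.

The function $\Psi(v)=ve^{1-v}$ satisfies $\Psi(v)=1+(v-1)^2\psi(v)$ with $\psi$ entire of order one. Hence $w_0=z-1$ and $w_j=\psi(v_{j-1})$ define a holomorphic map $\C^*\to Y_k$, along which $v_0=z$ and $v_j=\Psi(v_{j-1})$. Its height is at most $k$.

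Now take any holomorphic map in its homotopy class, and regard the $v_j$ as maps $\C^*\to\C^*$. Each has winding number one. We claim that for $j\geq1$:
\begin{enumerate}[label=(\alph*)]
\item $v_j$ does not have height $0$;
\item if $v_j$ has height at most $m\geq1$, then $v_{j-1}$ has height at most $m-1$.
\end{enumerate}
Here heights refer to the target $\C^*$, so they bound both $v_j$ and $1/v_j$. It follows from (a) and (b) that $v_k$ has height at least $k$, and hence so does the given map.

To prove the claim, write $V_j(\zeta)=v_j(e^\zeta)=e^{H_j(\zeta)}$. Then $H_j(\zeta+2\pi i)=H_j(\zeta)+2\pi i$, so $V_j$ is transcendental and $H_j'\not\equiv0$. Note that $v_j$ has height at most $m$ if and only if $|V_j^{\pm1}|\leq\exp_{m+1}(CR)$ on $\{|\zeta|\leq R\}$ for some $C$ and all large $R$. Since $(V_{j-1}-1)^2$ divides $V_j-1$, the function $V_{j-1}-1$ divides $H_j'$.

If $v_j$ has height $0$, then it is a constant multiple of $z$, and $H_j'\equiv1$. So $V_{j-1}$ omits $0$ and $1$, contrary to Picard's theorem. This proves (a).

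Suppose that $v_j$ has height at most $m\geq1$. The Borel--Carath\'eodory inequality gives $|H_j'|\leq\exp_m(CR)$ on $\{|\zeta|\leq R\}$. By Jensen's formula, the counting function of the $1$-points of $V_{j-1}$ is at most $\exp_{m-1}(CR)$. As $V_{j-1}$ omits $0$ and $\infty$, the second main theorem \cite[Chapter~2]{Hayman} gives
\[
T(R,V_{j-1})\leq2\exp_{m-1}(CR)
\]
for large $R$ outside a set of finite measure. By monotonicity this holds for all large $R$ after increasing $C$. Finally,
\[
\log\max_{|\zeta|\leq R}|V_{j-1}^{\pm1}|\leq3T(2R,V_{j-1})+O(1).
\]
Hence $|V_{j-1}^{\pm1}|\leq\exp_m(CR)$ on $\{|\zeta|\leq R\}$ for large $R$, which proves (b).
\end{proof}

\appendix

\section{Applying Theorems~\ref{t1} and~\ref{t3} to classical Oka principles}

\subsection{Sprays of finite height}
If the derivative at $t=0$ of a dominating spray is regular, it has a regular right inverse. The spray can then be normalized without increasing its height. This covers the following targets.

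\textit{Algebraically elliptic manifolds.} These are the smooth varieties with a regular dominating spray defined on an algebraic vector bundle. They include the algebraically subelliptic varieties~\cite{KZ} and the smooth flexible affine varieties~\cite{AFKKZ}. On an affine manifold the bundle is a quotient of a trivial one, so there is a normalized spray of height $0$.

\textit{Homogeneous manifolds.} If a linear algebraic group acts transitively on an affine manifold, the spray $s(y,t)=\exp(t)y$ has height at most $1$.

In both cases Theorem~\ref{t1} applies with $\omega=\exp_2$. Every homotopy class of maps from an affine manifold of dimension $n$ then contains a holomorphic map of height at most $2c(n)$. This bound depends neither on the target nor on the class.

\subsection{Targets that are not affine}
Let $Y$ be a quasi-projective algebraically elliptic manifold. By Jouanolou~\cite{Jouanolou} there is a torsor $\pi\colon\widetilde Y\to Y$ under a vector bundle such that $\widetilde Y$ is affine. The spray of $Y$ gives a regular map $\widetilde Y\times\C^m\to Y$ that equals $\pi$ at $t=0$ and is submersive in $t$ there. On an affine variety, torsors under vector bundles are trivial, and sections extend from closed subvarieties. So this map lifts to a regular map $\widetilde Y\times\C^m\to\widetilde Y$ that is the identity at $t=0$. Composing it with translations in the fibers of $\pi$ gives a regular dominating spray on $\widetilde Y$.

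Continuous maps $X\to Y$ lift to $\widetilde Y$. Hence each of them is homotopic to $\pi\circ\varphi$ with $\varphi$ holomorphic of height at most $2c(n)$. For example, let $A\subset\C^m$ be an algebraic subvariety of codimension at least two. Then $\C^m\setminus A$ is algebraically elliptic~\cite{Gromov}. So every continuous map $X\to\C^m\setminus A$ is homotopic to a holomorphic map whose components have height at most $2c(n)$.

\subsection{Vector bundles}
\begin{proof}[Proof of Corollary~\ref{bundles}]
Let $Y$ be the affine manifold of idempotent $m\times m$ matrices of a given rank. It is homogeneous under $\GL_m(\C)$. Every topological bundle of that rank is the image bundle of a continuous map $e\colon X\to Y$ for some $m$. By Theorem~\ref{t1} we may take $e$ holomorphic of height at most $2c(n)$. This proves that the correspondence is surjective.

The second fundamental form of the subbundle $e\,\C^m\subset X\times\C^m$ is bounded by $|de|$. So the curvature of the induced metric is bounded by $C|de|^2$ with respect to the Euclidean metric on $X$. By Lemma~\ref{extension}, this function has height at most $2c(n)$. By Grauert's theorem~\cite{Grauert}, every holomorphic bundle in the given topological class is isomorphic to $e\,\C^m$. This proves the statement on metrics.

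For injectivity, let $e_0$ and $e_1$ be idempotent matrices over $\cE(X)$ whose image bundles are topologically isomorphic. After adding zero blocks, they are homotopic as maps $X\to Y$. Join them by $e_0\circ d_t$, then by a smooth homotopy composed with $d_1$, and then by $e_1\circ d_{1-t}$. By Lemmas~\ref{extension} and~\ref{contraction}, the resulting homotopy $e_t$ is $\exp_k(R)$-controlled on $X_R\times[0,1]$ for some $k$ and all large $R$.

For idempotents $e$ and $e'$, the matrix $w(e',e)=\id+(e'-e)(2e-\id)$ satisfies $we=e'w$. Put $L(z)=\exp_{k'}(|z|+R_1)$ and $t_j(z)=\min(1,j/L(z))$. If $k'$ and $R_1$ are large, then
\[
w_j(z)=w\bigl(e_{t_{j+1}(z)}(z),\,e_{t_j(z)}(z)\bigr)
\]
satisfies $\|w_j-\id\|\leq1/2$ in the operator norm, and $w_j(z)=\id$ for $j\geq L(z)$. The locally finite product $a=\cdots w_2w_1w_0$ satisfies $ae_0a^{-1}=e_1$. Both $a$ and $a^{-1}$ are controlled on $X_R$ by an iterated exponential of $R$.

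Thus $(e_0,a)$ is a controlled lift of $(e_0,e_1)$ for the submersion
\[
h\colon Y\times\GL_m(\C)\to Y\times Y,\qquad h(e,a)=(e,aea^{-1}).
\]
This submersion has the dominating spray
\[
s(e,a,t)=\bigl(e,\ a\exp(ete+(\id-e)t(\id-e))\bigr),
\]
where $t$ is an $m\times m$ matrix. It has height at most $1$ and regular derivative at $t=0$. Theorem~\ref{t3} gives $a'\in\GL_m(\cE(X))$ with $a'e_0a'^{-1}=e_1$. So the two modules are isomorphic.
\end{proof}

\end{document}
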